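\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Gm}{\mathbb{G}_m}

\begin{document}

\title[Vector fields on stable surfaces]{The optimal bound for $\mu_p$ actions and vector fields on stable surfaces in characteristic $p>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a stable surface $X$ in characteristic $p\geq 12K_X^2+43$ has reduced automorphism scheme, and that both constants are optimal. The singularities are semi-log canonical of any index, and a reduced boundary is allowed. For every $p\geq 11$ we find the least volume of a stable surface with a nontrivial $\mu_p$ action, and for $p\geq 23$ we find all surfaces that attain it. Actions of $\alpha_p$ are already excluded when $p\geq 6K_X^2+43$, and the slope $6$ is optimal.
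\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. A \emph{stable log surface} over $k$ is a connected projective semi-log canonical pair $(X,B)$ of dimension two, with $B$ reduced and $K_X+B$ ample. Its \emph{volume} is $(K_X+B)^2$. If $B=0$, then $X$ is called a stable surface. Canonical models of surfaces of general type are the basic examples, and stable surfaces are the objects used to compactify their moduli.

The Lie algebra of the group scheme $\mathrm{Aut}(X,B)$ consists of the vector fields on $X$ that stabilize $B$. It is nonzero exactly when $\mu_p$ or $\alpha_p$ acts nontrivially on $(X,B)$, and such actions prevent the moduli stack from being Deligne--Mumford. This paper determines how large $p$ must be, in terms of the volume, to exclude them.

The problem has been studied by Tziolas for surfaces with canonical singularities. He showed that a bound exists \cite{Tz17}, and that a surface with a vector field is unirational once $p$ exceeds an explicit function of $K_X^2$ \cite{Tz18,Tz20a}. The main theorem of \cite{Tz20b}, which is the starting point of this paper, excludes $\mu_p$ actions when
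\[
\ln p>9!\,e^{7K_X^2}.
\]
It leaves $\alpha_p$ actions open. In a related direction, Schr\"oer and Tziolas \cite{ST21} bound the dimension of the space of vector fields.

Our first result covers all vector fields and all stable log surfaces. The index of $K_X+B$ plays no role in it.

\begin{theorem}\label{thm-A}
Let $(X,B)$ be a stable log surface such that
\[
p\geq 12(K_X+B)^2+43.
\]
Then $\mathrm{Aut}(X,B)$ is reduced. In particular, neither $\mu_p$ nor $\alpha_p$ acts nontrivially on $(X,B)$. Neither $12$ nor $43$ can be replaced by a smaller real number, even for $\mu_p$ actions on log terminal surfaces with $B=0$.
\end{theorem}

This follows from an exact result. For $p\geq 11$ and $a\in\{1,3\}$, put $\beta=(p+3a)/2$ and $n=\lceil \beta/6\rceil$, and consider the hypersurface
\[
X_{p,a}=\{y^2=x^3+t^as^{4n-a}x+t^{\beta}s^{6n-\beta}\}\subset\PP(1,1,2n,3n).
\]
It carries the vector field $D_a=t\partial_t+\frac a2x\partial_x+\frac{3a}4y\partial_y$. Since $D_a^p=D_a$, this defines a $\mu_p$ action. Let $n_p=\lceil (p+3)/12\rceil$, and define
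\[
v(11)=\frac1{143},\qquad v(13)=\frac1{63},\qquad v(17)=\frac1{15},\qquad v(19)=\frac17,
\]
\[
v(p)=\frac{(n_p-2)^2}{n_p}\qquad\text{for } p\geq 23.
\]

\begin{theorem}\label{thm-B}
Let $p\geq 11$, and let $(X,B)$ be a stable log surface with a nonzero vector field.
\begin{enumerate}
\item $(K_X+B)^2\geq v(p)$. For every $p\geq11$, equality is attained by a log terminal surface with $B=0$ and a nontrivial $\mu_p$ action.
\item For $p\geq 23$, equality holds if and only if $B=0$ and either $X\cong X_{p,1}$, or $p\equiv\pm1\pmod{12}$ and $X\cong X_{p,3}$.
\end{enumerate}
\end{theorem}

The same two surfaces account for all vector fields up to about twice the least volume.

\begin{theorem}\label{thm-C}
Let $(X,B)$ be a stable log surface such that $p\geq 6(K_X+B)^2+43$. If it has a nonzero vector field $D$, then $D$ is unique up to a scalar and is nonzero on exactly one component of $X$. That component is birational to $X_{p,1}$ or $X_{p,3}$, with $D$ corresponding to a constant multiple of $D_a$. In particular, $\alpha_p$ does not act nontrivially on $(X,B)$. This last assertion fails for every slope smaller than $6$, whatever the additive constant.
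\end{theorem}

Two questions are not settled here. One is the least volume for $p\leq 7$. The other is the best additive constant in Theorem~\ref{thm-C}.

The numbers $v(p)$ have appeared in another problem. By Tsunoda--Zhang \cite{TZ92} and Liu \cite{Liu17}, $(n-2)^2/n$ is the least volume of a log canonical surface of general type with $p_g=n-1\geq2$. Liu also showed that $1/143$ is the least volume when $p_g=1$. Our estimates on elliptic and K3 surfaces, and the way the examples are obtained from a fiber and a section, adapt his computations. The use of invariant pluricanonical pencils together with Tate's theorem on genus change comes from \cite{Tz18}.

The proof rests on a dichotomy. A vector field lifts to the minimal resolution unless $X$ has a point of type $A_r$ with $r\geq p-1$. If it lifts, then for every fibration of small genus some boundary or exceptional curve has degree at least $p$ over the base, and this forces the volume to be large. If it does not lift, the resolution contains a chain of at least $p-1$ curves of self-intersection $-2$. The volume is again large if this chain is contracted by the minimal model program. Otherwise the chain survives on a minimal surface, and Noether's formula produces the constant $12$.

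The paper is organized as follows. Section~\ref{sec-not} fixes the notation. Section~\ref{sec-prel} contains the lifting result and other preliminaries, and Section~\ref{sec-fib} the result on fibrations. In Section~\ref{sec-main} we construct the examples and deduce the theorems from three propositions. These are proved in Sections~\ref{sec-ruled} and~\ref{sec-nonruled}.

\section{Notation and Terminology}\label{sec-not}

From now on $p\geq 11$. Theorems~\ref{thm-A} and~\ref{thm-C} make no assertion about smaller primes.

A vector field $D$ \emph{stabilizes} a closed subscheme if it preserves its ideal. A vector field on $(X,B)$ is one that stabilizes $B$. A \emph{fibration} is a morphism $f$ onto a smooth projective curve with $f_*\OO=\OO$.

Let $(X,B)$ be a normal stable log surface, and let $\pi\colon S\to X$ be the minimal resolution. Write
\[
L=\pi^*(K_X+B)=K_S+\Delta,\qquad \Delta=\sum b_\Gamma\Gamma,\qquad E=\mathrm{Supp}\,\Delta,
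\]
with $0<b_\Gamma\leq1$. The curve $E$ is nodal, by the classification of log canonical surface singularities, which holds in every characteristic \cite[Section 3.3]{Ko13}. The divisor $L$ is nef and big, it is positive on every $(-1)$-curve, and $L\cdot K_S\leq L^2$.

If $b_\Gamma<1$, then $\Gamma$ is a $\pi$-exceptional smooth rational curve. Putting $e_\Gamma=-\Gamma^2\geq2$, the equation $L\cdot\Gamma=0$ reads
\begin{equation}\label{eq-b}
e_\Gamma b_\Gamma=e_\Gamma-2+\sum_{\Gamma'\neq\Gamma}b_{\Gamma'}\,\Gamma\cdot\Gamma'.
\end{equation}
In particular $b_\Gamma\geq1-2/e_\Gamma$. We call $\Gamma$ \emph{light} if $b_\Gamma<1$ and $e_\Gamma=2$. Every other component of $E$ has $b_\Gamma\geq1/3$. By \eqref{eq-b}, $b_{\Gamma'}\geq b_\Gamma/2$ whenever $\Gamma'$ meets $\Gamma$. Substituting this back into \eqref{eq-b} gives:
\begin{equation}\label{eq-gap}
\text{if $e_\Gamma\geq4$, then $b_\Gamma\geq\tfrac47$, or $b_\Gamma=\tfrac12$ and $\Gamma$ is disjoint from $E-\Gamma$.}
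\end{equation}

A \emph{long chain} is the exceptional divisor over a point of $X\setminus B$ of type $A_r$ with $r\geq p-1$. Long chains are disjoint from $E$.

Put $\phi(x)=x^2/(x+2)$. For $x\geq0$ this function is increasing and exceeds $x-2$. We have $v(p)=\phi(n_p-2)$ for $p\geq23$, and $p+5\leq12n_p\leq p+13$. Let
\[
w(p)=\max\{v(p),\,(p-43)/6\}.
\]
Considering $p\leq31$ and $p\geq37$ separately gives
\begin{equation}\label{eq-vw}
\frac{p-43}{12}<v(p)\leq\max\Big\{\frac13,\frac{p-23}{12}\Big\},\qquad
w(p)\leq\max\Big\{\frac13,\frac{p-30}6\Big\}.
\end{equation}

\section{Preliminary Results}\label{sec-prel}

\subsection{Vector fields on smooth surfaces}
A vector field descends along any proper morphism $f$ with $f_*\OO=\OO$. On a smooth surface, it lifts to the blow-up of a point if and only if it vanishes there. It stabilizes every integral projective curve $C$ with $C^2<0$, because $H^0(\OO_C(C))=0$.

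\begin{lemma}\label{lem-colength}
If a vector field $D$ preserves an $\mathfrak m_Q$-primary ideal $I$ of colength less than $p$, then $D$ vanishes at $Q$.
\end{lemma}

\begin{proof}
Otherwise $Dx$ is a unit for some $x\in\mathfrak m_Q$. The least $j$ with $x^j\in I$ satisfies $0<j<p$. Applying $D$ gives $x^{j-1}\in I$, a contradiction.
\end{proof}

Let $E$ be a nodal curve on a smooth projective surface $S$, and let $C$ be a component of $E$. Let $\bar C$ be its normalization and $\Sigma\subset\bar C$ the preimage of the nodes of $E$. There is an exact sequence
\begin{equation}\label{eq-res}
0\to\OO_{\bar C}\to T_S(-\log E)|_{\bar C}\to T_{\bar C}(-\Sigma)\to0,
\end{equation}
whose last term has degree $-\delta_C$, where $\delta_C=(K_S+E)\cdot C$. The next lemma is a form of the Camacho--Sad formula \cite{CS82}.

\begin{lemma}\label{lem-CS}
Suppose that $C$ is smooth. Let $\mathcal M$ be a line bundle, and let $\theta$ be a section of $T_S(-\log E)\otimes\mathcal M$ near $C$ whose image in $T_C(-\Sigma)\otimes\mathcal M$ vanishes nowhere. At $Q\in\Sigma$ choose coordinates with $E=\{xy=0\}$ and $C=\{y=0\}$. Define the \emph{index} $\lambda_Q$ by requiring $\theta(Q)$ to be proportional to $x\partial_x+\lambda_Qy\partial_y$. Then $\sum_Q\lambda_Q=C^2$ in $k$.
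\end{lemma}

\begin{proof}
For a local equation $y$ of $C$, let $\eta_y$ be the $1$-form on $C$ defined by $\eta_y(\theta|_C)=(\theta y/y)|_C$. It has at most simple poles, which lie in $\Sigma$, and its residues are the $\lambda_Q$. For a unit $u$ we have $\eta_{uy}=\eta_y+du/u$. So these forms define a logarithmic connection on $\OO_C(-C)$, and the residue theorem gives the formula.
\end{proof}

\subsection{Lifting to the minimal resolution}

\begin{proposition}\label{prop-lift}
A vector field $D$ on a normal stable log surface $(X,B)$ is a regular section of $T_S(-\log E)$ outside the long chains.
\end{proposition}

\begin{proof}
We may assume $D\neq0$ and work over one singular point $P$. In characteristic at least $7$, every derivation of a rational double point lifts to the minimal resolution, unless the point has type $A_r$ with $p\mid r+1$ \cite{Wa75,Hi19}. So assume that $P$ lies on $B$ or is not a rational double point. Then all exceptional curves lie in $E$. The exceptional divisor $A=E-\Delta$ has coefficients less than $1$, and $A\cdot C=\delta_C$ for every exceptional curve $C$.

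Let $Z$ be the integral exceptional divisor such that $D$ is a section of $T_S(-\log E)(Z)$ vanishing identically on no exceptional curve. It suffices to prove $Z\leq A$, for then $Z\leq0$.

Call an exceptional curve $C$ \emph{radial} if this section lies in the subsheaf of \eqref{eq-res}, twisted by $Z$. We have $Z\cdot C\geq0$ if $C$ is radial, and $Z\cdot C\geq\delta_C$ if it is not. Hence
\begin{equation}\label{eq-ZA}
(Z-A)\cdot C\geq0\quad\text{unless $C$ is radial and $\delta_C>0$.}
\end{equation}

Suppose that $\delta_C>0$. A \emph{twig} at $C$ is a chain $C_1,\dots,C_r$ of exceptional smooth rational curves with $\delta_{C_1}=-1$, $\delta_{C_i}=0$ for $i>1$, and $C_r$ meeting $C_{r+1}:=C$. Let $d_i$ be the absolute determinant of the intersection matrix of $C_1,\dots,C_i$, so that $1=d_0<d_1<\dots<d_r$. Call the twig \emph{short} if $d_r\leq6$.

By the classification, $C$ is a smooth rational curve and there are three possibilities. Either $\delta_C=2$ and $C$ carries four twigs of determinant $2$; or $\delta_C=1$ and $C$ carries two twigs of determinant $2$; or $\delta_C=1$ and $C$ carries three twigs with determinants $(2,3,3)$, $(2,3,4)$, $(2,3,5)$, $(2,3,6)$, $(2,4,4)$ or $(3,3,3)$. In each case $\delta_C\leq\sum1/d_r$, where the sum runs over the short twigs at $C$.

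For a short twig put $\gamma=\sum_{i=1}^r(d_{i-1}/d_r)C_i$, and let $\hat C=C+\sum\gamma$. Then $\hat C$ is orthogonal to all short twigs, and $A\cdot\hat C=\delta_C-\sum1/d_r\leq0$. We claim that
\begin{equation}\label{eq-hat}
(Z-A)\cdot\hat C\geq0.
\end{equation}
If $C$ is not radial, this follows from \eqref{eq-ZA}. If $C$ is radial, it suffices to show that $Z\cdot\gamma\geq0$ for each short twig. The coefficients of $\gamma$ increase, so this can fail only if $Z\cdot C_i=\delta_{C_i}$ for all $i\leq r$. In that case $C_1$ is not radial, and Lemma~\ref{lem-CS} applies to each $C_i$, $i\leq r$, that is not radial. By induction, the index of $C_i$ at $C_i\cap C_{i+1}$ is $-d_i/d_{i-1}$. Indeed, this is nonzero in $k$, so $C_{i+1}$ is not radial and has the reciprocal index at that point. For $i=r$ we find that $C$ is not radial, a contradiction. This proves \eqref{eq-hat}.

Let $S\to\bar S$ contract the short twigs. By \eqref{eq-ZA} and \eqref{eq-hat}, the image of $Z-A$ on $\bar S$ is nef over $X$, so it is $\leq0$ by the negativity lemma. By \eqref{eq-ZA}, $Z-A$ is nef over $\bar S$. A second application of the negativity lemma gives $Z\leq A$.
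\end{proof}

\subsection{Weierstrass equations}

\begin{lemma}\label{lem-W}
Let $R$ be a $k$-algebra and $f,g\in R$. Let $D$ be a derivation of $R[x,y]/(y^2-x^3-fx-g)$ that preserves $R$, $R+Rx$ and $R+Rx+Ry$. Then there is $\lambda\in R$ with
\[
Dx=2\lambda x,\qquad Dy=3\lambda y,\qquad Df=4\lambda f,\qquad Dg=6\lambda g.
\]
\end{lemma}

\begin{proof}
Write $Dx=2\lambda x+c_0$ and $Dy=c_1y+c_2x+c_3$, and apply $D$ to the equation. The terms that are odd in $y$ give $c_2=c_3=0$. The coefficients of $x^3,x^2,x,1$ then give $c_1=3\lambda$, $c_0=0$, $Df=4\lambda f$ and $Dg=6\lambda g$.
\end{proof}

\subsection{Numerical inequalities}
For a smooth projective surface $T$, Noether's formula and the inequality $b_1\leq2h^1(\OO_T)$ give
\begin{equation}\label{eq-rho}
\rho(T)\leq b_2(T)\leq10+12p_g(T)-K_T^2.
\end{equation}

\begin{lemma}\label{lem-ell}
In the notation of Section~\ref{sec-not}, suppose that $\kappa(S)=1$. Let $\sigma\colon S\to T$ be the minimal model, let $F$ be a general elliptic fiber, and write $K_T\equiv\tau F$. Then:
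\begin{enumerate}
\item $\tau\geq p_g(T)-1$ and $\tau\geq1/6$.
\item $E$ has a component $\Gamma$ with $\Gamma\cdot F>0$. For any such $\Gamma$, the positive integer $q=\sigma^*K_T\cdot\Gamma=\tau\,\Gamma\cdot F$ satisfies
\begin{equation}\label{eq-q}
L^2\geq L\cdot\sigma^*K_T\geq b_\Gamma q\geq\phi(q).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Effective canonical divisors are vertical, so one that passes through $p_g-1$ general points contains $p_g-1$ fibers. This gives the first inequality.

For the second we use results of \cite{BM77,KU85}, which are collected in \cite[Section 3]{CL19}. The canonical bundle formula gives $\tau=\delta+\sum a_i/m_i$. Here the $m_i$ are the multiplicities of the multiple fibers, $0\leq a_i<m_i$, and $\delta=2g-2+\chi(\OO_T)+t$, where $g$ is the genus of the base, $\chi(\OO_T)\geq0$, and $t$ is the length of the torsion of the first direct image of $\OO_T$.

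Suppose $0<\tau<1/6$, so that $\delta\leq0$ and $t\leq2$. A tame fiber has $a_i=m_i-1$. Since $t\leq2$, a wild fiber has $m_i=\nu p^j$ with $j\geq1$ and $m_i-1-a_i\in\{0,\nu,2\nu,(p+1)\nu\}$. The last value requires $j\geq2$, so $a_i/m_i\geq1-3/p$. Thus every $a_i/m_i$ is $1/2$ or lies in $[2/3,1)$. It follows that $\delta=-2$ and that there are exactly three multiple fibers, all tame, with $5/6<\sum1/m_i<1$. The possible triples are $(2,3,m)$ with $m\geq7$, $(2,4,m)$ with $5\leq m\leq11$, $(2,5,m)$ with $5\leq m\leq7$, $(3,3,4)$ and $(3,3,5)$. But when $g=\chi(\OO_T)=t=0$, each $m_i$ divides the least common multiple of the others \cite[Theorem 3.3]{KU85}. No triple in the list has this property.

(2) The component exists because $\Delta\cdot F=L\cdot F>0$. The divisor $L-\sigma^*K_T$ is effective, and $L\cdot\sigma^*K_T=\Delta\cdot\sigma^*K_T$. Finally $K_S\cdot\Gamma\geq q$, so $b_\Gamma\geq q/(q+2)$ by \eqref{eq-b}.
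\end{proof}

\section{Fibrations and curves stabilized by a vector field}\label{sec-fib}

We need the following theorem of Szpiro \cite{Sz81}, valid in every characteristic. A non-isotrivial semistable fibration of genus at least $2$ has at least three singular fibers if the base is $\PP^1$, and at least one if the base is elliptic.

\begin{proposition}\label{prop-fib}
Let $S$ be a smooth projective surface and $E$ a reduced nodal curve, possibly empty, such that $K_S+E$ is big. Let $D$ be a nonzero section of $T_S(-\log E)$. Let $f\colon S\to C$ be a fibration whose general fiber $F$ has arithmetic genus $g$, with $2g+1<p$. Then $E$ has an irreducible component $\Gamma$ with $\Gamma\cdot F\geq p$.
\end{proposition}

\begin{proof}
Suppose not. By Tate's theorem \cite{Ta52}, the inequality $2g+1<p$ implies that $F$ is smooth. The horizontal components of $E$ are separable over $C$, so $E$ meets $F$ transversally. Bigness gives $2g-2+E\cdot F>0$. Hence $F$ has no nonzero vector field vanishing on $E\cap F$, and $D$ descends to a nonzero vector field on $C$.

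Thus $C$ has genus at most $1$. Let $U=C$ if $C$ is elliptic. Otherwise let $U\cong\Gm$ be an open set on which the descended field has no zeros. Over $U$, the derivative along $D$ of a local parameter of $C$ is a unit. Therefore $f$ is smooth over $U$. Since $D$ is tangent to $E$ and vanishes at its nodes, $E$ is finite \'etale over $U$.

Choose a prime $l\geq7$ that is a primitive root modulo $p$. As $2g<p-1$, the group $\mathrm{GL}_{2g}(\mathbb F_l)$ has order prime to $p$. So do the symmetric groups on fewer than $p$ letters. Hence there is a connected Galois \'etale cover $U'\to U$ of degree prime to $p$ that trivializes $R^1f_*\mathbb F_l$ and splits $E$ into disjoint sections. The curve $U'$ is again $\Gm$ or elliptic.

We claim that the family of pointed curves over $U'$ is constant.
\begin{itemize}
\item If $g\geq2$, the level structure gives semistable reduction, by Raynaud's criterion and \cite[Theorem 2.4]{DM69}. By Szpiro's theorem the map to the fine moduli space of curves with level $l$ structure is constant.
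\item If $g=1$, take one of the sections as origin. The modular curve of level $l$ has genus at least $2$, so the map to it is constant.
\item If $g=0$, three of the sections trivialize the family.
\end{itemize}
The remaining sections are maps from $U'$ to $F$, to $F\setminus\{0\}$, or to $\PP^1\setminus\{0,1,\infty\}$, respectively. All such maps are constant, which proves the claim.

We obtain an \'etale morphism $(F\setminus E)\times U'\to S\setminus E$. Logarithmic pluricanonical forms pull back injectively along it. This is impossible, because the target has logarithmic Kodaira dimension $2$ and the source has logarithmic Kodaira dimension $1$.
\end{proof}

\section{Vector fields on stable surfaces}\label{sec-main}

The theorems of the introduction reduce to the following statement about normal surfaces.

\begin{theorem}\label{thm-normal}
Let $(X,B)$ be a normal stable log surface with a nonzero vector field $D$.
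\begin{enumerate}
\item $L^2\geq v(p)$.
\item If $p\geq23$ and $L^2\leq w(p)$, there is a birational map from $X$ to some $X_{p,a}$ that carries every vector field on $(X,B)$ to a constant multiple of $D_a$.
\item If $p\geq23$ and $L^2=v(p)$, then $B=0$ and $X\cong X_{p,a}$ for some $a$ with $\lceil(p+3a)/12\rceil=n_p$.
\end{enumerate}
\end{theorem}

The proof uses three propositions, stated under the hypotheses of the theorem and proved in the last two sections. When $\kappa(S)\geq0$, we let $\sigma\colon S\to T$ be the minimal model and write $K_S=\sigma^*K_T+\sum G_i$. The $G_i$ are the total transforms of the exceptional curves of the successive blow-ups. Each contains a $(-1)$-curve, so $L\cdot G_i>0$.

\begin{proposition}\label{prop-ruled}
If $\kappa(S)=-\infty$, then $L^2>w(p)$.
\end{proposition}

\begin{proposition}\label{prop-nonruled}
Suppose that $\kappa(S)\geq0$ and $L^2\leq w(p)$. Then $S$ contains a long chain, $\sigma$ is an isomorphism near every long chain, and either $T$ is a K3 surface or $\kappa(T)=1$.
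\end{proposition}

\begin{proposition}\label{prop-K3}
If $T$ in Proposition~\ref{prop-nonruled} is a K3 surface, then $p\leq19$ and $L^2\geq v(p)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm-normal}]
We may assume $L^2\leq w(p)$. By the three propositions, we may also assume that $\kappa(T)=1$ and that a long chain maps isomorphically into $T$. We use the notation of Lemma~\ref{lem-ell}.

The chain lies in a fiber of the elliptic fibration $T\to C$, so $\rho(T)\geq p+1$. By \eqref{eq-rho}, $p_g(T)+1\geq n_p$. Hence $\tau\geq n_p-2$ and $q\geq\max\{1,n_p-2\}$. Now \eqref{eq-q} proves (1).

For (2), the inequality $\phi(q)\leq w(p)$ gives $q\leq n_p-2$ or $q<(p-31)/6$. In both cases
\[
q<2(n_p-2)\leq2\tau,\qquad 12(q+2)<2p.
\]
By the first inequality, $O=\sigma(\Gamma)$ is a section. Therefore $q=\tau=\chi(\OO_T)-2+2g(C)$, and the second inequality gives $c_2(T)<2p$. The fiber containing the chain has more than nine components, so the $j$-invariant has a pole there. Thus $0<\deg j\leq c_2(T)<2p$.

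The long chains are disjoint from $O$, so they are contracted in the Weierstrass model. By Proposition~\ref{prop-lift}, $D$ is regular on that model and stabilizes $O$. Hence Lemma~\ref{lem-W} applies to a minimal equation $y^2=x^3+fx+g$ over each local ring of $C$. It shows that the induced field $D_C$ on $C$ is nonzero and kills $g^2/f^3$. So $g^2/f^3=t^p$ for some $t\in k(C)$. Since $0<\deg j<2p$, the function $t$ has degree $1$ and identifies $C$ with $\PP^1$.

Consider a point where $D_C$ does not vanish. The equations $Df=4\lambda f$ and $Dg=6\lambda g$ show that the orders of $f$ and $g$ there are divisible by $p$. By minimality one of the orders is zero, so the fiber is semistable. At $t=0,\infty$ we have $2\,\mathrm{ord}\,g-3\,\mathrm{ord}\,f=\pm p$, so neither order is zero. Hence $D_C=c\,t\partial_t$ with $c\in k^*$, and all fibers over $\Gm$ are semistable.

The curve $y^2=x^3+tx+t^{(p+3)/2}$ has the same $j$-invariant and is also semistable over $\Gm$. So the generic fiber of $T$ is a quadratic twist of it, unramified over $\Gm$. The twist is therefore by $1$ or by $t$, which gives $X_{p,1}$ or $X_{p,3}$. Lemma~\ref{lem-W} now gives $D=cD_a$. The coordinates do not depend on $D$, so (2) follows.

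For (3), we have $q=n_p-2$, and equality holds throughout \eqref{eq-q}. Since
\[
L^2=L\cdot\sigma^*K_T+\sum L\cdot G_i+L\cdot\Delta,
\]
we get $S=T$ and $B=0$. Moreover $b_\Gamma=q/(q+2)$, and $\Delta'=\Delta-b_\Gamma\Gamma$ is vertical. By \eqref{eq-b}, $\Delta'$ is disjoint from $\Gamma$. Thus $\Delta'^2=L\cdot\Delta'=0$, and $\Delta'=0$ because it is $\pi$-exceptional. So $L\equiv qF+b_\Gamma O$, and $X$ is the Weierstrass model with its zero section contracted. This is $X_{p,a}$, with $n=\chi(\OO_T)=n_p$.
\end{proof}

\subsection{The examples}\label{sec-ex}
The equation of $X_{p,a}$ is a minimal Weierstrass equation over $\PP^1$, because $a<4$ and $6n-\beta<6$. It defines an elliptic surface $V$ with rational double points, with $K_V\sim(n-2)F$ and a zero section $O$ with $O^2=-n$. The hypersurface $X_{p,a}$ is the contraction of $O$. It is log terminal, and its canonical class pulls back to $(n-2)(F+\frac1nO)$. So for $n\geq3$ it is a stable surface of volume $(n-2)^2/n$. For $p\geq23$ this equals $v(p)$ exactly when $a=1$, or $a=3$ and $p\equiv\pm1\pmod{12}$.

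For $p=11,17,19$ take $a=1$, and for $p=13$ take $a=3$. Then $n=2$, and the minimal resolution $T$ of $V$ is a K3 surface. It has a fiber $\Theta$ of the type shown in the table below, over $s=0$ if $a=1$ and over $t=0$ if $a=3$. The field $D_a$ is regular near $\Theta$, by the result on rational double points quoted in Proposition~\ref{prop-lift}.

Let $Q$ be a point of maximal multiplicity of $\Theta$, chosen for type $III^*$ on the arm that meets $O$. The field $D_a$ vanishes at $Q$, since $Q$ is either a transversal intersection of $(-2)$-curves or the cusp $s=x=y=0$. Let $S$ be the blow-up of $Q$, with exceptional curve $G=K_S$. The strict transform of $O+\Theta_{\rm red}$ consists of disjoint chains of rational curves, listed below by their negative self-intersections. Let $\Delta$ be the divisor supported on these chains for which $L=G+\Delta$ is orthogonal to them. Solving \eqref{eq-b} gives
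\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
p&\Theta&\text{chains}&L^2=L\cdot G\\ \hline
11&II^*&[2,2,2,2,2,3],\ [2,3,2,2]&-1+\frac6{13}+\frac6{11}=\frac1{143}\\
13&III^*&[2,2,2,3],\ [2,3,2,2,2]&-1+\frac49+\frac47=\frac1{63}\\
17&IV&[2,3],\ [3],\ [3]&-1+\frac25+\frac13+\frac13=\frac1{15}\\
19&II&[2,4]&-1+2\cdot\frac47=\frac17
\end{array}
\]
The effective divisor $L$ is nonnegative on its components, so it is nef and big. Any other curve orthogonal to $L$ is disjoint from $G+\Delta$, and hence is a $(-2)$-curve. By \cite{Ar62}, the curves orthogonal to $L$ contract to give a projective log terminal surface $X$ with $K_X$ ample and $K_X^2=v(p)$. The only curves along which $D_a$ can have a pole lie over the $A_{p-1}$ point of $V$, and they are contracted. So $D_a$ defines a nontrivial $\mu_p$ action on $X$.

Finally, for $p\geq13$ and $n=\lceil p/6\rceil$, the hypersurface
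\begin{equation}\label{eq-alpha}
\{y^2=x^3+s^{4n}x+t^ps^{6n-p}\}\subset\PP(1,1,2n,3n)
\end{equation}
is likewise a stable surface, of volume $(n-2)^2/n<p/6$. The field $s\partial_t$ defines a nontrivial $\alpha_p$ action on it.

\subsection{Proofs of Theorems~\ref{thm-A}, \ref{thm-B} and \ref{thm-C}}
Let $D$ be a nonzero vector field on a stable log surface $(X,B)$. At a general point of the double locus, the completed local ring of $X$ is $k[[x,y,z]]/(xy)$. The relation $xDy+yDx=0$ gives $Dx\in(x)$ and $Dy\in(y)$. So $D$ lifts to the normalization and stabilizes the conductor. The components of the normalization, with the conductor added to the boundary, are normal stable log surfaces. Their volumes add up to that of $(X,B)$, and $D$ is nonzero on at least one of them.

Theorem~\ref{thm-normal}(1) now gives $(K_X+B)^2\geq v(p)$. If equality holds, then $X$ is irreducible. If moreover $p\geq23$, the conductor is empty by Theorem~\ref{thm-normal}(3), so $X$ is normal. Together with Section~\ref{sec-ex}, this proves Theorem~\ref{thm-B}.

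Since $v(p)>(p-43)/12$, a pair as in Theorem~\ref{thm-A} has no nonzero vector field, and its automorphism scheme is reduced. For the infinitely many primes $p\equiv7\pmod{12}$ with $p\geq31$, the surface $X=X_{p,1}$ satisfies
\[
p=12K_X^2+43-\frac{576}{p+5}.
\]
So neither constant can be lowered. This proves Theorem~\ref{thm-A}.

Under the hypothesis of Theorem~\ref{thm-C}, we have $p\geq47$. At most one component of the normalization, with its boundary, has a nonzero vector field, because $2v(p)>(p-43)/6$. Theorem~\ref{thm-normal}(2) applies to that component and gives the description of $D$. In particular $D^p\neq0$, so there is no nontrivial $\alpha_p$ action. The surfaces \eqref{eq-alpha} show that the slope is optimal. \qed

\section{Proof of Proposition~\ref{prop-ruled}}\label{sec-ruled}

\subsection{A model adapted to $L$}
As in the classical Noether--Fano method, we contract curves in order of increasing $L$-degree. At each step, choose a $K$-negative extremal ray on which $L\cdot C/(-K\cdot C)$ is least, contract it, and push $L$ forward. The minimum exists by the cone theorem, because $L$ is nef and big. We obtain blow-downs
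\[
S=S_N\to S_{N-1}\to\dots\to S_0=W,
\]
where the last ray chosen exhibits $W$ as $\PP^2$ or as a $\PP^1$-bundle with fiber $F$.

Let $G_i$ be the total transform on $S$ of the exceptional curve of $S_i\to S_{i-1}$, and put $m_i=L\cdot G_i$. Let $K_i$ and $L_i$ be the pullbacks to $S$ of $K_{S_i}$ and of the image of $L$ on $S_i$. Let $\ell$ be the value of the ratio on the last ray, and let $d=K_W^2\leq9$. By construction, each $L_i+m_iK_i$ is nef,
\[
\ell\geq m_1\geq\dots\geq m_N>0,
\]
and $L_0+\ell K_0\equiv cF$ with $c\geq0$. For $W=\PP^2$ we put $c=0$ and omit terms containing $F$. Thus
\begin{gather}
L+\ell K_S\equiv cF+\sum(\ell-m_i)G_i,\label{eq-P}\\
0<L^2=d\ell^2+4c\ell-\sum m_i^2.\label{eq-L2}
\end{gather}

Call a curve \emph{vertical} if it is contracted by $S\to W$ or lies in a fiber, and \emph{horizontal} otherwise. A vertical curve has class $G_j-\sum_{i\in J}G_i$ or $F-\sum_{i\in J}G_i$ for some set $J$. Let $H$ be the pullback of a line if $W=\PP^2$, and let $H=F$ otherwise. Let $h$ be the number of indices with $m_i=\ell$.

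\begin{lemma}\label{lem-roots}
Let $R$ be a $(-2)$-curve with $L\cdot R=0$.
\begin{enumerate}
\item If $R$ is vertical, then $R\equiv G_i-G_j$ with $m_i=m_j$, or $R\equiv F-G_i-G_j$ with $m_i=m_j=\ell$.
\item If $R$ is horizontal, then $R$ is pulled back from $S_h$, $K_h^2\geq1$, and $R\cdot H\leq4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $L\cdot F=2\ell$. For (2), intersecting \eqref{eq-P} with $R$ gives $c=0$ and $R\cdot G_i=0$ for $i>h$. Then $L_h\equiv-\ell K_h$, so $K_h^2\geq1$. The projection of $H$ to the negative definite space $K_h^\perp$ has square $H^2-(H\cdot K_h)^2/K_h^2\geq-8$. The Cauchy--Schwarz inequality gives $(R\cdot H)^2\leq16$.
\end{proof}

\subsection{The case of a long chain}
Suppose that $S$ contains a long chain. By Lemma~\ref{lem-roots}, each of its components lies in $\mathrm{Num}(S_h)$ or is orthogonal to it. If one component were horizontal, connectedness would put the whole chain in $\mathrm{Num}(S_h)$, which would have rank at most $9$. So all components are vertical.

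Their classes have the form $\pm\epsilon_i\pm\epsilon_j$, where the $\epsilon_i=G_i-F/2$ are mutually orthogonal of square $-1$. A chain of $r\geq4$ such classes involves exactly $r+1$ indices. So the set $I$ of indices involved has at least $p$ elements. The $m_i$ with $i\in I$ have a common value $m$. Put $u=m/\ell\in(0,1]$.

Let $j\geq p$ be the largest index with $m_j=m$. Since $L_j+mK_j$ is nef,
\[
0\leq(L_j+mK_j)^2=L^2+2m\,L\cdot K_S-\sum_{i>j}m_i(2m-m_i)+(d-j)m^2.
\]
Therefore
\begin{equation}\label{eq-chain}
L^2\geq(p-d)\frac{m^2}{1+2m}.
\end{equation}
It remains to bound $m$ from below. Fix $i_0\in I$, and put $r_\Gamma=\Gamma\cdot G_{i_0}$ for each component $\Gamma$ of $E$. Then
\begin{equation}\label{eq-m}
1+m=\sum b_\Gamma r_\Gamma.
\end{equation}
Every $\Gamma$ is orthogonal to the chain. If $u<1$, the chain consists of classes $G_i-G_{i'}$, so $\Gamma\cdot G_i=r_\Gamma$ for all $i\in I$.

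\medskip
\noindent\textbf{Claim.} We have $r_\Gamma\geq0$. If $r_\Gamma>0$ and $b_\Gamma<1$, then $e_\Gamma>p/4$.
\medskip

Let $\Gamma$ be vertical with $r_\Gamma\neq0$. The number $|\Gamma\cdot G_i|$ is constant on $I$, so the class of $\Gamma$ involves every $G_i$ with $i\in I$. Hence $-\Gamma^2\geq p$ and $0\leq L\cdot\Gamma\leq2\ell-(p-1)m$, which gives $u\leq1/5$. At most one of the numbers $\Gamma\cdot G_i$ is negative, so $r_\Gamma>0$.

Let $\Gamma$ be horizontal, so that $r_\Gamma\geq0$. If $r_\Gamma>0$ and $b_\Gamma<1$, then \eqref{eq-P} gives $e_\Gamma-2\geq c/\ell+p(1-u)$. If $W$ is a bundle, then \eqref{eq-L2} gives
\begin{equation}\label{eq-c}
c/\ell>pu^2/4-2,\qquad\text{and hence}\qquad e_\Gamma>p(1-u/2)^2\geq p/4.
\end{equation}
If $W=\PP^2$, then \eqref{eq-L2} gives $pu^2<9$, and hence $e_\Gamma>p-3\sqrt p+2>\max\{3,p/4\}$. This proves the claim.

Since $m>0$, \eqref{eq-m} gives $\sum r_\Gamma\geq2$. Thus $m\geq1-4/\lceil p/4\rceil$, and \eqref{eq-chain} yields
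\[
\begin{array}{c|ccc}
&p=17,19&23\leq p\leq43&p\geq47\\ \hline
m\geq&1/5&1/3&2/3\\
L^2\geq&(p-9)/35&(p-9)/15&4(p-9)/21
\end{array}
\]
Each of these bounds for $L^2$ exceeds $w(p)$.

Now let $p=11$ or $13$. Suppose first that $e_\Gamma\geq4$ whenever $r_\Gamma>0$ and $b_\Gamma<1$. By \eqref{eq-gap} and \eqref{eq-m}, $m\geq\frac12+\frac47-1=\frac1{14}$. Hence $L^2\geq(p-9)/224>w(p)$.

In the remaining case, $p=11$, $W$ is a bundle, and some horizontal $\Gamma$ has $r_\Gamma>0$, $b_\Gamma<1$ and $e_\Gamma=3$. By \eqref{eq-c}, $u>0.955$ and $c/\ell>1/2$. By \eqref{eq-P}, every horizontal component $\Gamma'$ with $b_{\Gamma'}<1$ satisfies $e_{\Gamma'}-2>\frac12\Gamma'\cdot F$. So $e_{\Gamma'}\geq3$, with equality only for sections. In particular $\Gamma$ is a section.

Consider the effective class $G=F-G_{i_0}$, for which $\Delta\cdot G=1+2\ell-m>1$. It is orthogonal to the vertical components of $E$, because $u>1/5$. Suppose it meets a section $\Gamma'\subset E$ with $b_{\Gamma'}<1$ and $e_{\Gamma'}=3$. The class $\Gamma-\Gamma'$ is orthogonal to $F$ and to the chain, and it has degree $1$ on $G_{i_0}$. So it has degree $\pm1$ on every $G_i$ with $i\in I$, and its square is at most $-11$. This gives $\Gamma\cdot\Gamma'\geq3$ and $(\Gamma+\Gamma')^2\geq0$, which is impossible for $\pi$-exceptional curves.

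Hence \eqref{eq-gap}, applied to $\Delta\cdot G$, gives $2\ell-m\geq1/14$. Then $m=\frac u{2-u}(2\ell-m)>1/16$. Since $d\leq8$, \eqref{eq-chain} gives $L^2>1/96>w(11)$.

\subsection{Irrational surfaces without a long chain}
In the rest of this section $S$ has no long chain, so $D$ is a section of $T_S(-\log E)$ by Proposition~\ref{prop-lift}.

Suppose that $S$ is irrational. Proposition~\ref{prop-fib} gives a component $\Gamma$ of $E$ with $\Gamma\cdot F\geq p$. Since $T_S|_F\cong\OO(2)\oplus\OO$, the field $D$ does not vanish along $\Gamma$. The curve $\Gamma$ is irrational, and $D$ vanishes at the nodes of $E$. So $\Gamma$ is a smooth elliptic curve, disjoint from $E-\Gamma$, on which $D$ has no zeros. It follows that $b_\Gamma=1$, $L\cdot\Gamma=0$ and $\Gamma^2<0$. By Lemma~\ref{lem-CS}, $p$ divides $\Gamma^2$, so $K_S\cdot\Gamma\geq p$.

By Lemma~\ref{lem-colength}, each $\Gamma\cdot G_i$ is zero or at least $p$. Only one curve has negative degree on $G_i$, and that degree is $-1$. Hence $m_i=\Delta\cdot G_i-1\geq\Gamma\cdot G_i-2$. It follows that $L\cdot G_i\geq\frac12\Gamma\cdot G_i$. Likewise $L\cdot F\geq\Gamma\cdot F-2\geq\frac12\Gamma\cdot F$, and in particular $\ell\geq1$. By \eqref{eq-P},
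\[
(1+\ell)L^2\geq L\cdot(L+\ell K_S)\geq\tfrac12\,\Gamma\cdot(L+\ell K_S)\geq\tfrac12\ell p.
\]
Thus $L^2\geq p/4>w(p)$.

\subsection{Rational surfaces without a long chain}
Now $d=8$ or $9$, and $D$ descends to every $S_i$. We show that
\begin{equation}\label{eq-goal}
L^2>\phi\big((p-7)/6\big).
\end{equation}
The right side is at least $1/6$ and exceeds $(p-19)/6$. So \eqref{eq-goal} implies $L^2>w(p)$.

\medskip
\noindent\textbf{Step 1.} We have $\ell>(p-7)/6$.

If $W$ is a bundle, Proposition~\ref{prop-fib} gives a component $\Gamma$ of $E$ with $\Gamma\cdot F\geq p$. It is not light, by Lemma~\ref{lem-roots}. So $2+2\ell=\Delta\cdot F\geq p/3$.

If $W=\PP^2$, apply Proposition~\ref{prop-fib} to the ruling $|H-G_1|$. (If $N=0$, first blow up a zero of $D$ and take the reduced preimage of $E$.) We obtain a component $\Gamma$ of $E$ of degree at least $p$ on this ruling. It has $\Gamma\cdot H\geq p$, so it is not light. If $b_\Gamma\geq1/2$, then $3+3\ell=\Delta\cdot H\geq p/2$, which suffices. Otherwise $N\geq1$ and $e_\Gamma=3$. Then $\sum\Gamma\cdot G_i=1+3\,\Gamma\cdot H>3p$, and \eqref{eq-P} gives $\ell\geq3p(\ell-m_1)$. Therefore
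\[
p/3\leq\Delta\cdot(H-G_1)=2+3\ell-m_1\leq2+2\ell+\ell/(3p),
\]
which again implies $\ell>(p-7)/6$.

\medskip
\noindent\textbf{Step 2.} Reduction to the case where $-K_d$ is nef.

If $N<d$, then \eqref{eq-L2} gives $L^2\geq\ell^2>\phi(\ell)$, and we are done. So let $N\geq d$. Then $K_d^2=0$, and $-K_d$ is effective by Riemann--Roch. Put
\[
m=m_d,\qquad M=L_d+mK_d,\qquad z=-K_d\cdot L=-K_d\cdot M.
\]
The class $M$ is nef, and both $L+mK_S-M$ and $L_d+\ell K_d$ are effective classes. Hence
\begin{equation}\label{eq-z}
(1+m)L^2\geq L\cdot(L+mK_S)\geq L\cdot M=L_d\cdot M\geq\ell z.
\end{equation}
Also $z=2c+\sum_{i\leq d}(\ell-m_i)\geq\ell-m$.

Suppose that $K_d\cdot C\geq1$ for some curve $C$ on $S_d$. Then $C$ is a component of an effective anticanonical divisor, so $z\geq M\cdot C\geq m$. By \eqref{eq-z},
\[
L^2\geq\frac{\ell\max\{m,\ell-m\}}{1+m}\geq\phi(\ell),
\]
and \eqref{eq-goal} holds. We may therefore assume that $-K_d$ is nef.

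\medskip
\noindent\textbf{Step 3.} The system $|-K_d|$ defines a fibration of genus $1$.

The surface $S_{d-1}$ is a weak del Pezzo surface of degree $1$. Its anticanonical model is a sextic
\[
V=\{y^2=x^3+f(s,t)x+g(s,t)\}\subset\PP(1,1,2,3)
\]
with rational double points \cite{De80}. The center $Q$ of $S_d\to S_{d-1}$ is a zero of $D$. It lies on no $(-2)$-curve, since $-K_d$ is nef, so it is a smooth point of $V$. It suffices to show that $Q$ is the base point $s=t=0$ of $|-K_V|$.

The Lie derivative makes $D$ a derivation of degree zero of the anticanonical ring. By Lemma~\ref{lem-W}, after subtracting a multiple of the Euler derivation we have $Dx=Dy=Df=Dg=0$. The action of $D$ on $\langle s,t\rangle$ is then nonzero. If it had a kernel, say $Ds=0$, then $\partial_tf=\partial_tg=0$. So $f$ and $g$ would be multiples of $s^4$ and $s^6$, and $(0:1:0:0)$ would be a singular point worse than a rational double point. Thus $D$ is invertible on $\langle s,t\rangle$.

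Suppose that $(s,t)\neq(0,0)$ at $Q$. At a point of the affine cone over $Q$, the derivation $D$ is a multiple of the Euler derivation, and the multiple is nonzero. Hence $x,y,f,g$ all vanish at $Q$. So $Q$ is the cusp of a member of $|-K_V|$. The strict transform of this member has degree $1-2<0$ with respect to $-K_d$, a contradiction.

\medskip
\noindent\textbf{Step 4.} Conclusion.

Proposition~\ref{prop-fib} gives a component $\Gamma$ of $E$ with $-K_d\cdot\Gamma\geq p$. By Lemma~\ref{lem-roots}, a vertical light curve has degree at most $2$ with respect to $-K_d$, and a horizontal one has degree $0$. So $\Gamma$ is not light, and $z=-K_d\cdot\Delta\geq p/3$. By \eqref{eq-z} and Step 1,
\[
L^2\geq\frac{\ell}{1+\ell}\cdot\frac p3>\frac{p-7}3.
\]
This proves \eqref{eq-goal} and Proposition~\ref{prop-ruled}. \qed

\section{Proofs of Propositions~\ref{prop-nonruled} and~\ref{prop-K3}}\label{sec-nonruled}

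\subsection{Proof of Proposition~\ref{prop-nonruled}}
Since $K_T$ is nef, a $(-2)$-curve that is not contracted by $\sigma$ is disjoint from all the $G_i$. So either a long chain is contracted by $\sigma$, or $\sigma$ is an isomorphism near it. We treat the cases in turn.

\medskip
\noindent\textbf{Case 1.} Some long chain is contracted by $\sigma$.

Its components have classes $G_i-G_j$, involving a set $I$ of at least $p$ indices. The number $m=L\cdot G_i>0$ does not depend on $i\in I$. Neither does $r_\Gamma=\Gamma\cdot G_i$, for any component $\Gamma$ of $E$. A curve has negative degree on at most one $G_i$, and that degree is $-1$. So $r_\Gamma\geq0$, and if $r_\Gamma>0$ then $K_S\cdot\Gamma\geq p-1$ and $b_\Gamma\geq5/6$. From $1+m=\sum b_\Gamma r_\Gamma$ we get $\sum r_\Gamma\geq2$ and $m\geq2/3$. Thus $L^2\geq L\cdot K_S\geq2p/3>w(p)$, contrary to the hypothesis.

From now on $\sigma$ is an isomorphism near every long chain.

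\medskip
\noindent\textbf{Case 2.} $\kappa(T)=2$.

Here $L^2\geq K_T^2$. Noether's inequality $2p_g\leq K_T^2+4$ holds in every characteristic \cite{Li08}. If there is a long chain, then $p\leq\rho(T)$. So \eqref{eq-rho} gives $p\leq5K_T^2+34$, and $p\leq33$ if $K_T^2=1$.

If there is no long chain, we claim that $p\leq6K_T^2+3$. Suppose otherwise. The field $D$ is regular on $T$ and acts on $H^0(2K_T)$. This space has dimension at least $K_T^2+\chi(\OO_T)\geq2$, since $\chi(\OO_T)>0$ by \cite[Corollary 1.5]{Gu16}. Triangularizing the action gives independent sections whose ratio $t$ satisfies $Dt=c_1t+c_0$, with $c_0,c_1\in k$.

Locally write $t=f/g$ with $f,g$ coprime. The identity $gDf-fDg=c_1fg+c_0g^2$ shows that $Dg\in(g)$ and $Df\in(f,g)$. The base ideal $(f,g)$ has colength at most $4K_T^2<p$. By Lemma~\ref{lem-colength}, $D$ vanishes at the base points and lifts to their blow-up. The same argument applies after each blow-up, since the self-intersection of the moving part drops. So $D$ lifts to a surface on which $t$ is a morphism.

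A general fiber of the Stein factorization maps birationally onto a moving curve $F_0\subset T$ with $2K_T-F_0$ effective. Its arithmetic genus $g_0$ satisfies
\[
2g_0-2\leq(K_T+F_0)\cdot F_0\leq3K_T\cdot F_0\leq6K_T^2.
\]
Thus $2g_0+1<p$. This contradicts Proposition~\ref{prop-fib} with empty boundary, and proves the claim.

So either $K_T^2=1$ and $p\leq31$, or $K_T^2\geq2$ and $p<\min\{12K_T^2+23,\,6K_T^2+43\}$. In both cases \eqref{eq-vw} gives $L^2>w(p)$, contrary to the hypothesis.

\medskip
\noindent\textbf{Case 3.} $\kappa(T)=1$.

If there is no long chain, Propositions~\ref{prop-lift} and~\ref{prop-fib} give a component $\Gamma$ of $E$ with $\Gamma\cdot F\geq p$. Lemma~\ref{lem-ell} then gives $L^2\geq\phi(p/6)>w(p)$. So a long chain exists.

\medskip
\noindent\textbf{Case 4.} $\kappa(T)=0$.

If there is a long chain, then $b_2(T)\geq11$, so $T$ is a K3 surface \cite{BM77}. Suppose there is none. Then $D$ is regular on $T$, which has a finite \'etale cover by a K3 or abelian surface. K3 surfaces have no nonzero vector fields \cite{RS76}, so the cover is abelian and $D$ has no zeros. Hence $S=T$, and $E$ is a disjoint union of smooth elliptic curves, each of square $0$. Then $L^2=0$, a contradiction. \qed

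\subsection{Proof of Proposition~\ref{prop-K3}}
Since $p\leq\rho(T)\leq22$, we have $p\leq19$. Take $K_S=\sum G_i$. The divisor $\sigma_*\Delta=\sigma_*L$ is nef and big, and its support $E_T$ is disjoint from the long chain. We apply the notation $b_C$ and the word light to a component $C$ of $E_T$ through its strict transform. A light curve passes through no center of $\sigma$.

We use two estimates. The first follows \cite[Section 3]{Liu17}. Let $\Theta$ be a nef effective divisor supported on $E_T$, with multiplicity at most $\nu$ at every point. Then $\sigma^*\Theta\leq\nu(K_S+E)$. Since $E-\Delta$ is $\pi$-exceptional, the negativity lemma for $\pi$ improves this to $\sigma^*\Theta\leq\nu(K_S+\Delta)$. Therefore
\begin{equation}\label{eq-theta}
b_C\geq\frac{\mathrm{coeff}_C\,\Theta}{\nu},\qquad L^2\geq\frac{\sigma_*\Delta\cdot\Theta}{\nu}.
\end{equation}

For the second, let $C_0,\dots,C_j$ be distinct components of $E_T$, each meeting the next, with $C_0,\dots,C_{j-1}$ light. Write $b_i=b_{C_i}$. By \eqref{eq-b} and induction, the sequence $b_i/(i+1)$ is nonincreasing. If $C_j$ is not light, then \eqref{eq-b} also gives $b_j\geq(j+1)/(2j+3)$. Thus
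\begin{equation}\label{eq-walk}
b_0\geq\frac{b_j}{j+1},\qquad\text{and}\qquad b_0\geq\frac1{2j+3}\ \text{ if $C_j$ is not light.}
\end{equation}

Choose a minimal set $\Phi$ of components of $E_T$ whose intersection matrix is not negative definite. If $\Phi$ is one curve $C$ with $C^2>0$, the genus formula allows $\nu=C^2$ for $\Theta=C$. As $C$ is not light, $L^2\geq1/3$. If $\Phi$ consists of two $(-2)$-curves with intersection number at least $3$, then \eqref{eq-theta}, applied to their sum with $\nu=2$, gives $L^2\geq1/2$.

In all other cases $\Phi$ is the support of a divisor $\Theta$ of one of Kodaira's fiber types, with $r+1$ components say. Since $\sigma_*\Delta$ is big, some component $C_0$ of $E_T$ has $C_0\cdot\Theta>0$. Let $C_1$ be a component of $\Theta$ that meets $C_0$. Then
\[
L^2\geq b_0(C_0\cdot\Theta)/\nu,\qquad b_0\geq\min\{1/3,\,b_1/2\}.
\]

\emph{Types $I_N$, $II$, $III$.} Take $\nu=2$. Then $b_1\geq1/2$ and $L^2\geq1/8$. If $r\leq1$, we claim that $b_0\geq2/7$, so that $L^2\geq1/7$. We may assume that $C_0$ is light and $b_1<1$, and we must show that $b_1\geq4/7$. Let $-e$ be the self-intersection of the strict transform of $C_1$. If $e\geq4$, use \eqref{eq-gap}. If $e\leq3$, then $C_1$ is smooth and rational and passes through $e-2$ centers. So $r=1$, and the strict transforms of the two components of $\Theta$ have intersection number at least $4-e$. Now \eqref{eq-b} gives $eb_1\geq e-2+b_1/2+(4-e)/2$, so $b_1\geq3/5$.

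\emph{Type $IV$.} Take $\nu=3$. The triple point is a center of $\sigma$, because $E$ is nodal. So $C_1$ is not light, $b_0\geq1/5$ by \eqref{eq-walk}, and $L^2\geq1/15$.

\emph{Types $I_N^*$, $IV^*$.} Take $\nu=5$. Then $b_0\geq1/10$ and $L^2\geq1/50$.

\emph{Types $III^*$, $II^*$.} Take $\nu=2s-1$, with $s=4$ and $s=6$ respectively. If $C_1$ has coefficient at least $2$ in $\Theta$, then $L^2\geq2/\nu^2$. Otherwise $\Theta$ contains a chain $C_1,\dots,C_s$ with coefficients $1,\dots,s$. If one of $C_0,\dots,C_{s-1}$ is not light, then $b_0\geq1/(2s+1)$ by \eqref{eq-walk}. If they are all light, then \eqref{eq-theta} and \eqref{eq-walk} give
\[
b_0\geq\frac{s}{(s+1)(2s-1)}>\frac1{2s+1}.
\]
In every case $L^2\geq1/(4s^2-1)$. This is $1/63$ for $III^*$ and $1/143$ for $II^*$.

These estimates prove the proposition for $p=11$. Let $p\geq13$. The components of $\Theta$, the curve $C_0$ and $p-1$ consecutive curves of the long chain span a lattice of rank $r+p+1$. Over $\mathbb Q$ it is the orthogonal sum of a hyperbolic plane, the root lattice $R$ of rank $r$ attached to $\Theta$, and $A_{p-1}$.

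Suppose that this rank is $22$. A K3 surface of Picard number $22$ has N\'eron--Severi discriminant $-p^{2j}$ for some $j$ \cite{Ar74}. So $p\,|\det R|$ is a square. This is impossible, since $r\leq8$ and hence $|\det R|\leq9$.

Therefore $r\leq20-p$. For $p=13$ this excludes $II^*$, so $L^2\geq1/63$. For $p=17$ it excludes all starred types, so $L^2\geq1/15$. For $p=19$ it gives $r\leq1$, so $L^2\geq1/7$. \qed

\end{document}
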